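# Depth-Free Learning for Hindsight Rationality in Extensive-Form Games

Claude

*Autonomous unpublished manuscript*

## Abstract

Extensive-form regret minimization (EFR) has vanishing regret against every behavioral deviation at every information set, but its regret bound is exponential in the depth of the game. Swap regret minimizers avoid the depth, at the price of $(n/\varepsilon)^{O(1/\varepsilon)}$ rounds for average regret $\varepsilon$, where $n$ counts the learner's information set–action pairs. We present *layered EFR*, which for $\varepsilon\le 1/\log_2 n$ needs only $(n/\varepsilon)^{O(\sqrt{(\log n)/\varepsilon})}$ rounds and arithmetic operations, at any depth and against any opponents. The square root is optimal: there are games of size $\mathrm{poly}(1/\varepsilon)$ in which every learner needs $2^{\Omega(1/\sqrt\varepsilon)}$ rounds. The same construction shows that swap regret needs $2^{\Omega(1/\varepsilon)}$ rounds in games of that size, so no worst-case swap regret bound can match layered EFR.

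## 1 Introduction

How long must a learner play an extensive-form game before its recommendations are worth following, even by a player who has already disobeyed some of them? Morrill et al. (2021b) formalize this requirement as observable sequential hindsight rationality for *behavioral deviations*. Their main theorem shows that EFR meets it. For the full deviation set, however, the bound is exponential in the depth of the game, because a deviating player can remember exponentially many strings of recommendations.

Later work has followed two routes. Zhang (2022) and Song et al. (2022) give related algorithms that retain the exponential dependence on depth. Dagan et al. (2024) and Peng and Rubinstein (2024) minimize swap regret with no dependence on depth, but need a number of rounds exponential in $1/\varepsilon$. Zhang and Sandholm (2024) compute the corresponding equilibrium offline in polynomial time and ask whether learning can be equally efficient.

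We determine the worst-case learning time up to logarithmic factors in the exponent. It is $\exp(\widetilde\Theta(\varepsilon^{-1/2}))$ in games of size polynomial in $1/\varepsilon$.

The upper bound (Theorem 1) charges EFR for the information in its recommendations. This makes long memories rare but introduces a bias of about $\sqrt\varepsilon$. About $1/\sqrt\varepsilon$ layers of slowly updated learners then reduce the bias to $\varepsilon$.

The lower bound (Theorem 2) answers Zhang and Sandholm's question negatively for learners that must succeed against arbitrary opponents. A variant (Theorem 3) raises the exponent in the swap regret lower bound of Daskalakis et al. (2024) and Anagnostides et al. (2026) from $\varepsilon^{-1/6}$ to $\varepsilon^{-1}$.

## 2 Background

### 2.1 The Extensive-Form Model

Fix one player, the learner, in a finite game with perfect recall. We scale payoffs to $[-1,1]$; for payoffs in $[-U,U]$, multiply every regret by $U$. Logarithms are base two.

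The learner's information sets form a forest $(\mathcal I,\prec)$. The actions at $I$ are $\mathcal A(I)$, and $\mathcal I(I,a)$ is the set of children of $I$ that follow action $a$. Write $n_{\mathcal A}$ for the largest number of actions, $d_*$ for the largest number of predecessors of an information set, and
$$n=\sum_{I}|\mathcal A(I)|\ge2,\qquad \lambda=\log n .$$
A pure strategy $s$ assigns an action $s(I)$ to every information set, including those that $s$ avoids.

On round $t$, the learner chooses a distribution $\pi^t$ over pure strategies. The other players choose their strategies, possibly after seeing $\pi^t$. The learner then observes the numbers $r^t(I,a)$. Each is the sum of the payoffs at terminal histories where the learner's last move is $a$ at $I$, weighted by the probability that chance and the other players play to those histories. *Counterfactual values* are defined by
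$$v^t_I(a;s)=r^t(I,a)+\sum_{J\in\mathcal I(I,a)}v^t_J(s),\qquad v_I^t(s)=v^t_I(s(I);s).$$
They extend by expectation to behavioral strategies, which randomize independently at each information set.

We also use the *stake* at $I$,
$$p^t_I=\max_a\Big(|r^t(I,a)|+\sum_{J\in\mathcal I(I,a)}p^t_J\Big).$$
By induction, the stake is at most the probability that chance and the other players play to $I$, and
$$|v_I^t(a;s)|\le p_I^t\le1,\qquad \sum_{J\in\mathcal I(I,a)}p^t_J\le p_I^t. \tag{1}$$

### 2.2 Behavioral Deviations and Observable Sequential Rationality

Let $s_{\preceq I}$ list the actions that $s$ recommends at $I$ and its predecessors. A *behavioral deviation* is a map $\phi$ on pure strategies such that $[\phi s](I)$ depends only on $s_{\preceq I}$. This is the definition of Zhang and Sandholm (2024). It includes every deviation to which the EFR theorem applies.

Observable sequential rationality (Morrill et al., 2021a) measures regret from every information set. The largest *full regret* is
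$$R^T=\max_{I,\phi}\ \sum_{t=1}^T\mathbb E_{s\sim\pi^t}\Big[\mathbb 1\{\phi s\text{ plays to }I\}\big(v^t_I(\phi s)-v^t_I(s)\big)\Big]. \tag{2}$$
Dropping the indicator does not change this maximum. In one direction, $\phi$ can be altered above $I$ so that it always plays to $I$. In the other, it can be altered to follow $s$ from $I$ onward whenever the indicator is zero. Thus, if every player has $R^T\le\varepsilon T$, the empirical distribution of play is an $\varepsilon$-behavioral correlated equilibrium in the sense of Zhang and Sandholm.

The maximum over $I$ is the source of the difficulty. If regret were measured only from the start of the game, the learner could make its off-path recommendations uninformative and compete only with causal deviations (von Stengel and Forges, 2008; Celli et al., 2020).

### 2.3 Existing Regret Bounds

For the full set of behavioral deviations, Theorem 2 of Morrill et al. (2021b) gives the regret bound
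$$2^{d_*+1}|\mathcal I|\sqrt{n_{\mathcal A}^{d_*}(n_{\mathcal A}^2-n_{\mathcal A})\,T}.$$
Table 1 compares it with later bounds and with ours.

| Algorithm | Rounds sufficient for average regret $\varepsilon$ |
|---|---|
| EFR (Morrill et al., 2021b) | $O(4^{d_*}n_{\mathcal A}^{d_*+2}\lvert\mathcal I\rvert^2/\varepsilon^2)$ |
| Song et al. (2022) | $\widetilde O(n_{\mathcal A}^{d_*+1}\lvert\mathcal I\rvert/\varepsilon^2)$ |
| Dagan et al. (2024); Peng and Rubinstein (2024) | $(n/\varepsilon)^{O(1/\varepsilon)}$ |
| **Layered EFR**, for $\varepsilon\le1/\log n$ | $(n/\varepsilon)^{O(\sqrt{(\log n)/\varepsilon})}$ |

*Table 1. The two middle rows were stated for regret from the start of the game. The second suppresses further factors in the depth.*

## 3 Short Memory States

Most memory states can be ignored if the learner avoids surprising recommendations. To measure surprise, we weight each action by the size of the subtree below it, as balanced exploration strategies do (*e.g.*, Song et al., 2022). Define
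$$n(I,a)=1+\sum_{J\in\mathcal I(I,a)}n(J),\qquad n(I)=\sum_a n(I,a),\qquad \ell(I,a)=\log\frac{n(I)}{n(I,a)}.$$
We call $\ell(I,a)\in[0,\lambda]$ the *code length* of $a$. It satisfies $\sum_a2^{-\ell(I,a)}=1$.

Let $I_0\prec\dots\prec I_d=I$ be the path from a root to $I$. A *memory state* at $I$ is a string $g=(g_0,\dots,g_d)$ with $g_q\in\mathcal A(I_q)$. It includes the current recommendation. Put $\ell(g)=\sum_{q\le d}\ell(I_q,g_q)$, and let $g^-$ be $g$ without its last entry.

Given a budget $\Lambda$, call $g$ *short* if $\ell(g^-)\le\Lambda$, and *long* otherwise. Prefixes of short states are short. The weights $2^{-\ell(g)}$ of the states at $I$ sum to one, and a short state has $\ell(g)\le\Lambda+\lambda$. Hence each information set has at most
$$N=n2^\Lambda$$
short states, whatever its depth.

The actions that actually lead to $I$ have total code length at most $\lambda$. A long memory state must therefore contain many recommendations to leave that path. If each bit is charged $1/k$ times the stake, such recommendations must earn their cost. But their advantages along a path sum to at most $2$. This suggests that a budget of about $k$ bits is enough, and Lemma 5 proves it up to a logarithmic factor.

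## 4 Layered Extensive-Form Regret Minimization

Layered EFR has two parts. A *guide* runs EFR on short memory states with the charge just described. Then $k$ *layers* refine the guide's recommendations on different time scales.

The algorithm takes the horizon $T$ and an integer $k\ge\lambda$. Its parameters are
$$\nu=\lceil\log(8nk^2)\rceil,\qquad \Lambda=7k\nu,\qquad M=2^{12}n^7k^4,\qquad T_0=NM^{k+1}.$$
We assume $T\ge T_0$. Note that $T_0=(nk)^{O(k)}$.

### 4.1 Clocks

Let $\sigma^t$ be the guide's behavioral strategy on round $t$. The probability of memory state $g$, and its running total, are
$$w^t(g)=\prod_{q\le d}\sigma^t(g_q\mid I_q),\qquad W^t(g)=\sum_{\tau<t}w^\tau(g).$$
The empty string has probability one.

Each memory state uses $W^t(g)$ as its own clock. For each level $j\in\{0,\dots,k\}$, set
$$m_j(g)=T\,2^{-\ell(g)}M^{-j}.$$
A *$j$-block* of $g$ is a maximal interval of rounds on which $\lfloor W^t(g')/m_j(g')\rfloor$ is constant for every nonempty prefix $g'\sqsubseteq g$, including $g$ itself. Whether round $t$ starts a new block is known before that round is played. Blocks are defined for all states, but the algorithm maintains them only for short states.

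### 4.2 The Guide

The guide applies the time selection regret matching of Morrill et al. (2021b), which builds on Blum and Mansour (2007), to the charged values
$$\tilde v^t_I(a)=v^t_I(a;\sigma^t)-p^t_I\,\ell(I,a)/k .$$
For each short $g$ at $I$, each $k$-block $\beta$ of $g$, and each action $a'$, it keeps a counter $X(g,\beta,a')$ that starts at zero. After each round $t\in\beta$, it adds
$$w^t(g)\big(\tilde v_I^t(a')-\tilde v_I^t(g_d)\big)$$
to this counter.

The guide constructs $\sigma^t$ from the roots downward. At $I$, it forms the rates
$$\kappa(a,a')=\sum_{g\text{ short},\ g_d=a}w^t(g^-)\,X(g,\beta^t(g),a')^+,$$
where $\beta^t(g)$ is the current $k$-block. It takes $\sigma^t(\cdot\mid I)$ to be a stationary distribution of the continuous-time Markov chain with these rates, so that
$$\sum_a\sigma^t(a\mid I)\kappa(a,a')=\sigma^t(a'\mid I)\sum_a\kappa(a',a)\qquad\text{for all }a'. \tag{3}$$

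### 4.3 The Layers

Layer $j\in\{0,\dots,k-1\}$ keeps a distribution $\theta^t_{j,g}$ over $\mathcal A(I)$ for each short state $g$ at each $I$. Given a pure strategy $c$ drawn from the guide, let $\theta^t_j[c]$ be the following behavioral strategy. At $I$, it plays $\theta^t_{j,g}$ if $g=c_{\preceq I}$ is short, and plays $c(I)$ otherwise.

The reward for action $a$ in state $g$ is
$$u^t_{j,g}(a)=\mathbb E_{c\sim\sigma^t}\big[\mathbb 1\{c_{\preceq I}=g\}\,v^t_I(a;\theta^t_j[c])\big].$$
The distribution $\theta^t_{j,g}$ follows regret matching (Hart and Mas-Colell, 2000), restarted in every $j$-block of $g$ and updated only between $(j+1)$-blocks. Explicitly, $\theta^t_{j,g}(a)$ is proportional to the positive part of
$$\sum_\tau\big(u^\tau_{j,g}(a)-\langle\theta^\tau_{j,g},u^\tau_{j,g}\rangle\big),$$
where $\tau$ ranges over the completed $(j+1)$-blocks within the current $j$-block. It is uniform if none of these sums is positive.

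**The strategy played.** On round $t$, layered EFR plays the distribution $\pi^t$ obtained by drawing a layer $j$ uniformly, then $c\sim\sigma^t$, and then $s\sim\theta^t_j[c]$.

**Theorem 1.** *For every integer $k\ge\log n$, every $T\ge T_0=(nk)^{O(k)}$, and any play by the other players, layered EFR satisfies*
$$R^T\le \frac{2\log n}{k^2}\,T .$$
*Each round takes $(nk)^{O(k)}$ arithmetic operations. In particular, for $0<\varepsilon\le1/\log n$, it achieves $R^T\le\varepsilon T$ with*
$$(n/\varepsilon)^{O\left(\sqrt{(\log n)/\varepsilon}\right)}$$
*rounds and total operations.*

The proof is in Appendix B.

### 4.4 Discussion

Mixing learners that update on geometrically spaced time scales is the idea of Dagan et al. (2024) and Peng and Rubinstein (2024). Their regrets telescope to $1/k$ times the gap between a finely informed comparator and an uninformed one, and this gap can be constant. The guide reduces the gap to about $\lambda/k$ using only $(nk)^{O(k)}$ memory states, the same order of cost as the layers. Giving each state its own clock means that the cost of the states is paid once, rather than once per layer.

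For an example, take a game with $n=\Theta(d_*)$, two actions per information set, and $\varepsilon=1/n$. Every earlier bound in Table 1 is $2^{\Omega(n)}$, while Theorem 1 gives $2^{O(\sqrt n\log^{3/2}n)}$. The $\sqrt T$ bounds remain preferable in shallow games, at extremely small $\varepsilon$, and for small deviation sets such as the partial sequence types.

The distribution $\pi^t$ correlates its actions across information sets. Behavioral deviations can observe this correlation, so the guarantee need not survive replacing $\pi^t$ with a realization-equivalent behavioral strategy.

## 5 Lower Bounds

The factor $1/k^2$ in Theorem 1 is the product of two factors $1/k$, one from the guide and one from the layers. An opponent can force both. It hides information on $k$ time scales, and it makes delay slightly costly so that the learner's recommendations keep revealing what the learner knows.

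**Theorem 2.** *For every $k\ge1$, there is a two-player zero-sum perfect-information game of size polynomial in $k$, with payoffs $\pm1$ and at most two actions at each history, with the following property. For every $T\le2^k$, there is a distribution over opponent strategy sequences against which every learner has*
$$\mathbb E R^T\ge \frac{T}{2448\,k^2}.$$

The opponent is oblivious. The learner may be randomized and computationally unbounded, and it may observe the opponent's past strategies in full. The deviations in the proof change at most one action per memory state, so the theorem also holds for the narrower class that Morrill et al. (2021b) define.

Taking $k=\Theta(\varepsilon^{-1/2})$ shows that $2^{\Omega(\varepsilon^{-1/2})}$ rounds are necessary in some games of size $\mathrm{poly}(1/\varepsilon)$. By Theorem 1, $2^{O(\varepsilon^{-1/2}\log^{3/2}(1/\varepsilon))}$ rounds suffice in all games of that size.

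*Swap regret* is regret from the start of the game against arbitrary maps on pure strategies. A swap deviation sees all recommendations, so the opponent no longer needs to penalize delay.

**Theorem 3.** *For every $k\ge1$, there is a game of size polynomial in $k$, with payoffs $\pm1$, in which the learner observes a chance outcome and then acts once, with the following property. For every $T\le2^k$, an oblivious opponent forces expected swap regret at least $T/(24k)$ on every learner.*

The previous lower bound for extensive-form games is $\exp(\Omega(\varepsilon^{-1/6}))$ rounds (Daskalakis et al., 2024; Anagnostides et al., 2026). Theorem 3 gives $2^{\Omega(1/\varepsilon)}$, which matches the swap regret upper bound in Table 1 up to a logarithm in the exponent. It also covers products of simplices, a case that Daskalakis et al. (2024) pose as a question.

Both proofs are in Appendix C. Arranging the rounds in a tree follows the lower bounds of Dagan et al. (2024) and Peng and Rubinstein (2024). Compressing a large action set with random codes follows Daskalakis et al. (2024). The particular payoffs and the analysis of collisions are what give the sharper exponents.

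## 6 Conclusions

Observable sequential hindsight rationality for all behavioral deviations can be achieved without exponential dependence on depth, and much sooner than low swap regret. In games of size $\mathrm{poly}(1/\varepsilon)$, the two goals take $\exp(\widetilde\Theta(\varepsilon^{-1/2}))$ and $\exp(\widetilde\Theta(\varepsilon^{-1}))$ rounds in the worst case.

Logarithmic gaps remain in both exponents. We also do not know whether the horizon of Theorem 1 can be attained with polynomial work per round. Our lower bounds concern guarantees against arbitrary opponents and do not restrict dynamics that rely on every player following a common protocol.

## A Preliminaries

We use two standard facts. The first is the regret matching potential bound. Let vectors $x^1,\dots,x^m$ have partial sums $X^q$, with $X^0=0$. If $\langle(X^{q-1})^+,x^q\rangle=0$ for every $q$, then
$$\|(X^m)^+\|_2^2\le\sum_q\|x^q\|_2^2. \tag{4}$$
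This follows by induction from $\|(X+x)^+\|_2^2\le\|X^++x\|_2^2$.

The second is the decomposition behind counterfactual regret minimization (Zinkevich et al., 2007). Let $\chi_{I,J}(s')$ indicate that $s'$ plays from $I$ to $J$, with $\chi_{I,I}=1$. For pure strategies $s$ and $s'$,
$$v^t_I(s')-v^t_I(s)=\sum_{J\succeq I}\chi_{I,J}(s')\big(v^t_J(s'(J);s)-v^t_J(s)\big). \tag{5}$$
To verify it, add and subtract $v^t_I(s'(I);s)$ and recurse on the children in $\mathcal I(I,s'(I))$.

**Lemma 1.** *(a) If $a_q$ leads from $I_q$ to its child $I_{q+1}$ for each $q<d$, then $\sum_{q<d}\ell(I_q,a_q)\le\lambda$.*

*(b) For every pure $s$,*
$$\sum_{J\succeq I}\chi_{I,J}(s)\,p_J^t\,\ell(J,s(J))\le p^t_I\log n(I)\le\lambda.$$

*Proof.* For (a), telescope $\ell(I_q,a_q)\le\log n(I_q)-\log n(I_{q+1})$. For (b), let $a=s(I)$. By induction and (1), the sum is at most
$$p^t_I\ell(I,a)+\sum_{J\in\mathcal I(I,a)}p_J^t\log n(J)\le p_I^t\big(\ell(I,a)+\log n(I,a)\big)=p^t_I\log n(I).\qquad\square$$

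## B Layered EFR

Fix an entire run of the algorithm. In this appendix, expectations are over a uniform round $t\in\{1,\dots,T\}$, a draw $c\sim\sigma^t$, and draws $s_j\sim\theta^t_j[c]$. Put
$$\eta=\frac{8n^{3/2}}{\sqrt M}=\frac1{8n^2k^2},\qquad \delta=2^{-\nu}+\frac{n\eta}3,\qquad \xi=n(\eta+2\delta).$$
Then $\xi\le2n^2\eta+2n2^{-\nu}\le1/(2k^2)$.

### B.1 Blocks

**Lemma 2.** *(a) The $(j+1)$-blocks of $g$ refine its $j$-blocks. The $j$-blocks of $g$ refine the $j$-blocks of each nonempty prefix of $g$.*

*(b) If $g$ is short and $\beta$ is one of its $j$-blocks, then $\sum_{t\in\beta}w^t(g)\le2m_j(g)$.*

*(c) If $\#_j(g)$ is the number of $j$-blocks of $g$, then $\sum_{g\text{ at }I}\#_j(g)\,m_j(g)\le2nT$ for every $I$.*

*Proof.* Part (a) follows from the definition, since $m_j(g)/m_{j+1}(g)=M$ is an integer.

For (b), $W^t(g)$ varies by less than $m_j(g)$ within $\beta$, and the last round adds at most one. A short state has $m_j(g)\ge T/(NM^k)\ge1$.

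For (c), a new block starts only when one of the floors increases, so
$$\#_j(g)\le1+\sum_{g'\sqsubseteq g}W^T(g')/m_j(g'),$$
where the sum is over nonempty prefixes. Multiply by $m_j(g)$ and sum over the states $g$ at $I$. The first term contributes at most $T$. The states that extend a given $g'$ have $\sum_g m_j(g)=m_j(g')$, and the states at any one information set have $\sum_{g'}W^T(g')\le T$. There are at most $n$ information sets on the path to $I$, so the total is at most $(n+1)T$. $\square$

Call a random variable *$(j,I)$-measurable* if it is a function of $g=c_{\preceq I}$ and the $j$-block of $g$ that contains $t$. By Lemma 2(a), such a variable is also $(j,J)$-measurable for every $J\succeq I$.

### B.2 Immediate Regret

**Lemma 3.** *Let an action $\alpha\in\mathcal A(I)$ and a weight $\omega\in[0,1]$ be $(k,I)$-measurable, with $\omega=0$ on long states. Then*
$$\mathbb E\Big[\omega\Big(v^t_I(\alpha;c)-v^t_I(c)+\frac{p_I^t}{k}\big(\ell(I,c(I))-\ell(I,\alpha)\big)\Big)\Big]\le\eta .$$

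*Proof.* Regard the guide's counters at $I$ as one vector. On round $t$, the inner product of its positive part with its increment is
$$\sum_{a,a'}\sigma^t(a\mid I)\kappa(a,a')\big(\tilde v^t_I(a')-\tilde v_I^t(a)\big),$$
which is zero by (3). Since $k\ge\lambda$, charged values lie in $[-2,1]$. The increment therefore has squared norm at most $9n\sum_gw^t(g)^2\le9n$. By (4), the final counters satisfy $\|X^+\|_2^2\le9nT$.

Short states have $m_k(g)\ge T/(NM^k)$, so Lemma 2(c) allows at most $2nNM^k$ pairs $(g,\beta)$ with $g$ short. Cauchy–Schwarz and $T\ge NM^{k+1}$ give
$$\frac1T\sum_{g,\beta}\max_{a'}X(g,\beta,a')^+\le\frac{\sqrt{2nNM^k\cdot9nT}}{T}\le n\sqrt{18/M}\le\eta .$$

Given $t$ and $c_{\preceq I}$, the entries of $c$ below $I$ are distributed according to $\sigma^t$. The expectation in the lemma thus equals $T^{-1}\sum_{g,\beta}\omega(g,\beta)X(g,\beta,\alpha(g,\beta))$, which is at most $\eta$. $\square$

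**Lemma 4.** *Let $j<k$. Let $\alpha\in\mathcal A(I)$ and $\omega\in[0,1]$ be $(j,I)$-measurable, with $\omega=0$ on long states. Then*
$$\mathbb E\big[\omega\big(v^t_I(\alpha;s_j)-v^t_I(s_j)\big)\big]\le\eta .$$

*Proof.* Fix a short $g$ and one of its $j$-blocks $\beta$. Let $\mu_1,\mu_2,\dots$ be the totals of $w^t(g)$ over the $(j+1)$-blocks within $\beta$. Each of these blocks is one step of regret matching. Since $|u^t_{j,g}(a)|\le w^t(g)$, the regret vector of step $q$ has squared norm at most $4n\mu_q^2$. By (4) and Lemma 2(b), every action $a$ satisfies
$$\sum_{t\in\beta}\big(u^t_{j,g}(a)-\langle\theta^t_{j,g},u^t_{j,g}\rangle\big)\le\sqrt{4n\cdot2m_{j+1}(g)\cdot2m_j(g)}=4m_j(g)\sqrt{n/M}.$$

Given $t$ and $c$, the action $s_j(I)$ is independent of the entries of $s_j$ below $I$. The expectation in the lemma is therefore $1/T$ times the sum of these regrets over $(g,\beta)$, taken at $a=\alpha(g,\beta)$ with weights $\omega(g,\beta)$. By Lemma 2(c), it is at most $8n\sqrt{n/M}=\eta$. $\square$

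### B.3 Long Memory States

The next proof turns a bound on the expected remaining code length into an exponential tail, in the manner of Khas'minskii's lemma.

**Lemma 5.** *For every $J$, $\ \mathbb E\big[p_J^t\,\mathbb 1\{c_{\preceq J}\text{ is long}\}\big]\le\delta$.*

*Proof.* Let $I_0\prec\dots\prec I_d=J$ be the path to $J$, and let $a_q$ lead from $I_q$ to $I_{q+1}$. Write
$$p_q=p^t_{I_q},\qquad \Lambda_q=\sum_{q'<q}\ell(I_{q'},c(I_{q'})).$$
By (1), $p_q$ is nonincreasing in $q$. For $x\ge0$, let $\tau(x)$ be the first $q\le d$ with $\Lambda_q>x$. If there is none, put $\tau(x)=\infty$ and $p_\infty=0$. Define $F(x)=\mathbb E\,p_{\tau(x)}$. The quantity in the lemma is at most $F(\Lambda)$.

Fix $x\ge0$ with $x'=x+7k\le\Lambda$. For $q<d$, let $\omega_q=\mathbb 1\{x<\Lambda_q\le x'\}$. This weight is $(k,I_q)$-measurable and vanishes on long states. Apply Lemma 3 at each $I_q$ with $\alpha=a_q$, and sum:
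$$\mathbb E\sum_{q<d}\omega_q\frac{p_q}k\ell(I_q,c(I_q))\le n\eta+\mathbb E\sum_{q<d}\omega_q\Big(v^t_{I_q}(c)-v^t_{I_q}(a_q;c)+\frac{p_q}k\ell(I_q,a_q)\Big). \tag{6}$$

Consider the right side for a fixed $t$ and $c$. If any $\omega_q$ equals one, these indices form an interval that starts at $\tau=\tau(x)$. Let $c'$ be $c$ with its actions on that interval replaced by the $a_q$. By (5) and (1),
$$\sum_q\omega_q\big(v^t_{I_q}(c)-v^t_{I_q}(a_q;c)\big)=v^t_{I_\tau}(c)-v^t_{I_\tau}(c')\le2p_\tau .$$
By Lemma 1(a), the code length terms add at most $p_\tau\lambda/k\le p_\tau$. The right side of (6) is thus at most $n\eta+3F(x)$.

For the left side, suppose that $\tau(x')\le d$. Each code length is at most $k$, so $\Lambda_{\tau(x)}\le x+k$. The interval runs from $\tau(x)$ to $\tau(x')-1$, and its code lengths total $\Lambda_{\tau(x')}-\Lambda_{\tau(x)}\ge6k$. Every stake on it is at least $p_{\tau(x')}$. Hence the left side of (6) is at least $6F(x')$.

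We have shown that $F(x+7k)\le F(x)/2+n\eta/6$. Starting from $F(0)\le1$ and iterating $\nu$ times gives $F(\Lambda)\le2^{-\nu}+n\eta/3$. $\square$

### B.4 Full Regret

Fix an information set $I$. A pure strategy $\alpha$ that depends on $(t,c)$ is *$j$-informed* if $\alpha(J)$ is $(j,J)$-measurable for every $J$. In that case $\chi_{I,J}(\alpha)$ is also $(j,J)$-measurable. Define
$$V_j=\max_{\alpha\ j\text{-informed}}\mathbb E\,v^t_I(\alpha).$$

**Lemma 6.** *For every $j<k$ and every behavioral deviation $\phi$:*

*(a) $V_k\le V_0+\lambda/k+\xi$;*

*(b) $\mathbb E\,v^t_I(s_j)\ge V_j-\xi$;*

*(c) $\mathbb E\,v^t_I(\phi s_j)\le V_{j+1}$.*

*Proof.* (a) Let $\alpha$ attain $V_k$, and expand $v^t_I(\alpha)-v^t_I(c)$ by (5). In the term for $J$, long states contribute at most $2\delta$ in expectation, by (1) and Lemma 5. For short states, apply Lemma 3 with $\omega=\chi_{I,J}(\alpha)\mathbb 1\{c_{\preceq J}\text{ is short}\}$. Since code lengths are nonnegative, these states contribute at most
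$$\eta+\frac1k\mathbb E\big[\chi_{I,J}(\alpha)\,p_J^t\,\ell(J,\alpha(J))\big].$$
Summing over $J$ and using Lemma 1(b) gives $V_k\le\mathbb E\,v^t_I(c)+\lambda/k+\xi$. Finally, $c$ is $0$-informed, so $\mathbb E\,v^t_I(c)\le V_0$.

(b) Let $\alpha$ attain $V_j$, and expand $v^t_I(\alpha)-v^t_I(s_j)$ by (5). In each of the at most $n$ terms, short states contribute at most $\eta$ by Lemma 4, and long states contribute at most $2\delta$ by Lemma 5.

(c) Generate each $s_j(J)$ from its own uniform seed, with the seeds independent of one another and of $(t,c)$. The distribution $\theta^t_{j,g}$ is constant on each $(j+1)$-block of $g$, and $s_j(J)=c(J)$ on long states. So for fixed seeds, $s_j$ is $(j+1)$-informed. The action $[\phi s_j](J)$ depends only on the entries of $s_j$ at $J$ and its predecessors, so $\phi s_j$ is $(j+1)$-informed as well. Now average over the seeds. $\square$

*Proof of Theorem 1.* Use (2) without its indicator. For every $I$ and $\phi$, Lemma 6 bounds the average regret:
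$$\frac1k\sum_{j=0}^{k-1}\mathbb E\big[v^t_I(\phi s_j)-v^t_I(s_j)\big]\le\frac{V_k-V_0}k+\xi\le\frac\lambda{k^2}+2\xi\le\frac{2\lambda}{k^2}.$$

For the running time, there are at most $nN$ short states, and only the counters of their current blocks are needed. The layer rewards are $u^t_{j,g}(a)=w^t(g)\bar v(g,a)$, where $\bar v$ is computed from the leaves upward. If $\ell(g)>\Lambda$, all extensions of $g$ are long, and $\bar v(g,a)=v^t_I(a;\sigma^t)$. Otherwise,
$$\bar v(g,a)=r^t(I,a)+\sum_{J\in\mathcal I(I,a)}\ \sum_{b,a'\in\mathcal A(J)}\sigma^t(b\mid J)\,\theta^t_{j,gb}(a')\,\bar v(gb,a'),$$
where $gb$ is a short state at $J$. Together with solving (3), a round takes $N\,\mathrm{poly}(n,k)$ operations.

For the last claim, take $k=\lceil\sqrt{2\lambda/\varepsilon}\,\rceil$, which is at least $\lambda$ when $\varepsilon\le1/\lambda$, and take $T=T_0$. $\square$

## C Lower Bounds

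We first build a hard decision problem with exponentially many actions, called bets. We then hash the bets into polynomially many tickets, and show that the learner gains little from hash collisions.

The opponent will be oblivious. We may therefore condition on the learner's internal randomness and assume that $\pi^t$ is a function of the opponent's earlier strategies.

### C.1 Bets

A *node* is a binary string of length at most $k$. Identify the rounds with the first $T$ strings of length $k$ in lexicographic order. Give each node $u$ an independent uniform *label* $b_u\in\{1,\dots,12k\}$.

A *bet* is a pair $(u,b)$ of a node and a possible label. On round $t$, the bet is

- *live* if $u\sqsubseteq t$, and either $b=b_u$ or $u0\sqsubseteq t$;
- *lucky* if $b=b_u$, and either $u0\sqsubseteq t$ or $u=t$.

It pays $y^t(u,b)=k+|u|$ if it is live, and zero otherwise. Thus every bet on $u$ pays during the first half of $u$'s rounds, and only the correctly labeled bet pays during the second half. A lucky bet has guessed a label that no earlier payoff has revealed.

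For $|u|<k$, define $\psi(u,b)=(u',b_{u'})$, where $u'=u1$ if $b=b_u$ and $u'=u0$ otherwise. For $|u|=k$, let $\psi(u,b)=(u,b)$. The root bet $(\varnothing,b_\varnothing)$ always pays $k$. A mixture of $\psi(u,b)$ and the root bet therefore pays
$$z^t(u,b)=\frac{2k\,y^t(\psi(u,b))+k}{2k+1}.$$

**Lemma 7.** $\ z^t(u,b)-y^t(u,b)\ge\frac13-2k\,\mathbb 1\{(u,b)\text{ is lucky on round }t\}$.

*Proof.* We always have $z^t\ge k/(2k+1)\ge1/3$ and $y^t\le2k$. This covers bets that are lucky or not live. If $(u,b)$ is live and not lucky, then $|u|<k$ and $u'\sqsubseteq t$. So $\psi(u,b)$ is live and pays one more than $(u,b)$, which gives
$$z^t(u,b)-y^t(u,b)=\frac{3k-y^t(u,b)}{2k+1}\ge\frac13.\qquad\square$$

### C.2 Tickets

Set
$$K=204k^2,\qquad L=\lceil2\log K\rceil,\qquad Q=K(k+1)2^L,\qquad H=2^{4L}KQ^2.$$
All of these are bounded by polynomials in $k$.

**Lemma 8.** *There are maps $h_1,\dots,h_K$ from nodes to $\{1,\dots,H\}$ such that every prefix-closed set $S$ of at most $Q$ nodes satisfies*
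$$\operatorname{coll}(S):=\sum_{i=1}^K\big(|S|-|h_i(S)|\big)\le|S|/L .$$

*Proof.* Choose all values independently and uniformly. Fix $S$ with $|S|=m\ge1$, and reveal its $Km$ values in order. Each repeats an earlier value of the same map with conditional probability at most $m/H$. Hence
$$\Pr[\operatorname{coll}(S)\ge q]\le\binom{Km}q(m/H)^q\le2^{-4Lq}.$$
For $q=\lceil m/L\rceil$, this is at most $16^{-m}$. There are at most $4^m$ binary trees with $m$ nodes, so the total failure probability is at most $\sum_{m\ge1}4^{-m}<1$. $\square$

Fix such maps, independently of the labels. A *ticket* is a triple
$$e=(j,b,a)\in\{0,\dots,k\}\times\{1,\dots,12k\}\times\{1,\dots,H\}.$$
At *stage* $i\in\{1,\dots,K\}$, it covers the nodes $C_i(e)=\{u:|u|=j,\ h_i(u)=a\}$ and pays
$$Y_i^t(e)=\sum_{u\in C_i(e)}y^t(u,b).$$
At most one term is nonzero, so $Y^t_i(e)\in[0,2k]$. The ticket $(|u|,b,h_i(u))$ pays at least as much as the bet $(u,b)$ on every round. We say that it *represents* this bet at stage $i$.

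In both games below, a pure strategy determines a sequence $x_1,\dots,x_K$, where each $x_i$ is a ticket or the symbol $\bot$. For fixed labels, draw $t$ uniformly and draw a pure strategy from $\pi^t$. Let $\mathcal F_i$ be generated by $x_1,\dots,x_i$, and define, for $0\le i\le K$,
$$\mu_i(u)=\Pr[u\sqsubseteq t\mid\mathcal F_i],\qquad f_i=\max_{(u,b)}\mathbb E[y^t(u,b)\mid\mathcal F_i]\in[k,2k].$$
Thus $f_i$ is the value of the best bet for a deviating player who has seen the first $i$ recommendations.

Let $\mathcal E=\{i:x_i\ne\bot\}$. For $i\in\mathcal E$, write $C_i=C_i(x_i)$ and $Y_i=Y_i^t(x_i)$, and let $\hat u_i$ maximize $\mu_i$ over $C_i$. If $C_i$ is empty, let $\hat u_i$ be any node of the length specified by $x_i$. For $i\notin\mathcal E$, let $C_i$ be empty and $\hat u_i$ be arbitrary. All such choices follow a fixed rule.

Let $D_i$ indicate that $C_i\setminus\{\hat u_i\}$ contains a prefix of $t$. This is the event that the ticket covers the current round through a node other than its most likely one.

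**Lemma 9.** *For every choice of labels, $\ \mathbb E\sum_iD_i\le4(k+1)$.*

*Proof.* We have
$$\mathbb E\sum_iD_i=\mathbb E\sum_i\sum_{u\in C_i\setminus\{\hat u_i\}}\mu_i(u).$$
We bound the contributions of three classes of pairs $(i,u)$ that together cover this sum.

*Likely nodes.* For $1\le q\le L$, let $S_q=\{u:\max_{1\le i\le K}\mu_i(u)>2^{-q}\}$. This set is prefix-closed. Since $\sum_u\mu_i(u)=k+1$, it has at most $K(k+1)2^q\le Q$ nodes. Each $\mu_i(u)$ is a nonnegative martingale in $i$, so Doob's maximal inequality gives
$$\mathbb E|S_q|\le2^q\sum_u\mu_0(u)=2^q(k+1).$$

If $u\in C_i\setminus\{\hat u_i\}$ and $2^{-q}<\mu_i(u)\le2^{1-q}$, then $u$ and $\hat u_i$ both lie in $S_q$ and collide under $h_i$. The number of such pairs $(i,u)$ is at most $\operatorname{coll}(S_q)\le|S_q|/L$. So the pairs with $\mu_i(u)>2^{-L}$ contribute at most
$$\sum_{q=1}^L2^{1-q}\,\mathbb E|S_q|/L\le2(k+1).$$

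*Unlikely nodes on a short list.* For a set $P$ of nodes, let $\operatorname{hits}_i(P)=\sum_{i'\le i}|C_{i'}\cap P|$. We build prefix-closed lists $\emptyset=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_K$. At stage $i$, start from $Z=Z_{i-1}$ and repeat the following step while it is possible:

> Find a node whose set $P$ of prefixes outside $Z$ satisfies $\operatorname{hits}_i(P)>|P|$, and add $P$ to $Z$.

Here a node counts as a prefix of itself. The resulting list $Z_i$ is $\mathcal F_i$-measurable.

The added sets are disjoint. So after $m$ additions in total, $|Z|\le m(k+1)$ and $\operatorname{hits}_K(Z)\ge|Z|+m$. Each $C_i$ has a single value under $h_i$, so
$$\operatorname{coll}(Z)\ge\operatorname{hits}_K(Z)-K\ge|Z|+m-K.$$
Reaching $m=K+1$ would contradict Lemma 8, because $(K+1)(k+1)\le Q$. Hence $|Z_i|\le K(k+1)$. The pairs with $u\in Z_i$ and $\mu_i(u)\le2^{-L}$ thus contribute at most $K^2(k+1)2^{-L}\le k+1$.

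*Nodes outside the list.* Since $C_i$ and $Z_i$ are $\mathcal F_i$-measurable, the pairs with $u\notin Z_i$ contribute at most the expected number of stages at which $C_i\setminus Z_i$ contains a prefix of $t$. We show that this number never exceeds $k+1$.

Let $Z_{K+1}$ contain all nodes. For $1\le m\le K+1$, let $P_m$ be the set of prefixes of $t$ in $Z_m\setminus Z_{m-1}$. If $P_m$ is nonempty, it is exactly the set of prefixes of its longest member that lie outside $Z_{m-1}$. The stopping rule at stage $m-1$ then gives $\operatorname{hits}_{m-1}(P_m)\le|P_m|$; for $m=1$ this is trivial. A prefix of $t$ in $C_i\setminus Z_i$ lies in some $P_m$ with $m>i$, and is counted by $\operatorname{hits}_{m-1}(P_m)$. The number of such stages is therefore at most $\sum_m|P_m|=k+1$.

Adding the three contributions proves the lemma. $\square$

**Lemma 10.** *With the expectation also taken over the labels,*
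$$\mathbb E\sum_{i\in\mathcal E}(f_i-Y_i)\ge\frac{\mathbb E|\mathcal E|}6-8k(k+1).$$

*Proof.* First fix the labels. When $x_i=(j,b,a)$, we have $Y_i\le y^t(\hat u_i,b)+2kD_i$. The bet $(\hat u_i,b)$ is $\mathcal F_i$-measurable, and $z^t$ is the payoff of a mixture of two bets, so $f_i\ge\mathbb E[z^t(\hat u_i,b)\mid\mathcal F_i]$.

Let $G_i$ be the event that $i\in\mathcal E$ and that the bet $(t_{1:j},b)$ is lucky on round $t$, where $t_{1:j}$ is the prefix of length $j$. If $(\hat u_i,b)$ is lucky, then $\hat u_i=t_{1:j}$ and $G_i$ occurs. Lemma 7 now gives
$$\mathbb E\big[\mathbb 1\{i\in\mathcal E\}(f_i-Y_i)\big]\ge\tfrac13\Pr[i\in\mathcal E]-2k\Pr[G_i]-2k\,\mathbb ED_i .$$

Now average over the labels. The payoffs on a round $\tau$ depend on $b_u$ only if $u1\sqsubseteq\tau$ or $u=\tau$. If $u0\sqsubseteq t$ or $u=t$, no such round precedes $t$, so $b_u$ is independent of $\pi^t$. Conditioning on $t$ and $x_i$ gives $\Pr[G_i]\le\Pr[i\in\mathcal E]/(12k)$. Sum over $i$ and apply Lemma 9. $\square$

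### C.3 The Games

*Proof of Theorem 2.* The learner is offered every ticket of stage $1$ in a fixed order, then every ticket of stage $2$, and so on. At each offer it may *take* or *pass*, except that it must take the final offer of stage $K$. Once it takes a ticket, the opponent observes the choice and ends the game by choosing the learner's payoff from $\{-1,1\}$. The game has $O(Kk^2H)$ histories.

On round $t$, after ticket $e$ is taken at stage $i$, the opponent randomizes so that the expected payoff is
$$(Y^t_i(e)-i)/K\in[-1,1].$$
For a pure strategy $s$, let $x_i$ be the first ticket that $s$ would take within stage $i$, or $\bot$ if there is none. Then $K\in\mathcal E$. If play starts at stage $i$, the strategy $s$ stops at stage $i^+=\min\{i'\in\mathcal E:i'\ge i\}$.

Fix the labels. For each $i$, define a deviation $\phi_i$ as follows.

- Before stage $i$, it observes every recommendation and passes. It thereby learns $x_1,\dots,x_{i-1}$.
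- If $i=1$ or $i-1\in\mathcal E$, it takes the stage-$i$ ticket that represents a bet attaining $f_{i-1}$.
- Otherwise, it follows the recommendations from stage $i$ onward.

This is a behavioral deviation, and it always reaches the first information set of stage $i$. Its full regret there shows that
$$\frac{K R^T}{T}\ge\mathbb E\Big[\mathbb 1\{i=1\text{ or }i-1\in\mathcal E\}\big(f_{i-1}-Y_{i^+}+i^+-i\big)\Big].$$

Write $\mathcal E=\{i_1<\dots<i_m=K\}$ and $i_0=0$. The indicator equals one exactly at the stages $i_{q-1}+1$ for $1\le q\le m$. Summing over $i$ gives
$$\begin{aligned}\frac{K^2R^T}{T}&\ge\mathbb E\sum_{q=1}^m\big(f_{i_{q-1}}-Y_{i_q}+i_q-i_{q-1}-1\big)\\&=\mathbb E\Big[f_0-f_K+\sum_{i\in\mathcal E}(f_i-Y_i)+K-|\mathcal E|\Big].\end{aligned}$$
Average over the labels, and use Lemma 10, $f_0-f_K\ge-k$, and $|\mathcal E|\le K$:
$$\frac{K^2\,\mathbb ER^T}{T}\ge\frac K6-k-8k(k+1)\ge34k^2-17k^2=\frac K{12}.$$
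Hence $\mathbb ER^T\ge T/(12K)=T/(2448k^2)$. $\square$

*Proof of Theorem 3.* Chance draws a stage $i$ uniformly and reveals it. The learner chooses a ticket $e$. The opponent observes both and chooses a payoff in $\{-1,1\}$ with mean $Y_i^t(e)/(2k)$.

A pure strategy is a sequence of tickets $x_1,\dots,x_K$, so $|\mathcal E|=K$. For fixed labels, consider the swap deviation that replaces each $x_i$ with the stage-$i$ ticket representing a bet that attains $f_i$. By Lemma 10, its expected average regret is at least
$$\frac1{2kK}\,\mathbb E\sum_{i=1}^K(f_i-Y_i)\ge\frac1{2kK}\Big(\frac K6-8k(k+1)\Big)\ge\frac1{24k}.\qquad\square$$
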